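\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}^2}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\rr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\Cy}{\mathscr{C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Rs}{\mathcal{R}}
\newcommand{\hd}{\tfrac{\delta}{2}}

\begin{document}
\title[Large covers and resonances near $\delta/2$]{Large covers of hyperbolic surfaces and resonances near $\delta/2$}
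\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Convex co-compact groups, resonances, Selberg zeta function, $L$-functions, Alon--Boppana bound, congruence subgroups}

\begin{abstract}
Let $X$ be a non-elementary convex co-compact hyperbolic surface of infinite area, with limit set of dimension $\delta$. We prove that every cover of $X$ of degree $n$ has at least $cn$ resonances in any prescribed neighbourhood of the segment $[\delta/2,\delta]$. Both the abscissa $\delta/2$ and the order $n$ are optimal. For congruence covers, and for all covers that converge locally to the plane, we show that the number of resonances in a small disc of radius $r$ about $\delta/2$ is asymptotic to an explicit multiple of $nr^3$. The main tool is a local functional equation at $s=\delta/2$ for twisted Selberg zeta functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

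On a hyperbolic surface of infinite area, the decay of waves is governed by resonances. Much is known about regions that contain none of them. It is harder to prove that resonances are present in a given region, because they are not the spectrum of a self-adjoint operator. This paper treats the existence problem at low frequency, for covers of large degree.

Throughout, $\Gamma\subset PSL_2(\R)$ is a non-elementary, torsion-free, convex co-compact group such that $X=\Gamma\backslash\hh$ has infinite area. We write $\Lambda$ for its limit set and $\delta\in(0,1)$ for the dimension of $\Lambda$. Resonances are the poles of the meromorphic continuation of $(\Delta_X-s(1-s))^{-1}$, see \cite{Bo}. Their set, with multiplicities, is denoted by $\Rs_X$. It lies in $\{\Re s\le\delta\}$ and contains $\delta$, and the value of $\delta$ does not change in finite covers.

Jakobson and Naud \cite{JN1} conjectured that $\{\Re s=\delta/2\}$ is the critical line for the resonances of $X$. Magee and Naud \cite{MN2}, and Calder\'on, Magee and Naud \cite{CMN}, proved that a random cover of large degree has, with high probability, no new resonance in a given compact subset of $\{\Re s>\delta/2\}$. It is conjectured in \cite{MN2} that this is optimal at bounded frequency. The known existence results, due to Jakobson, Naud and Soares \cite{JNS} and to Soares \cite{So}, concern special families of covers. For congruence covers they reach the abscissa $\delta-3/4$.

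As in \cite{JNS}, we study resonances through $L$-functions. Let $\rr$ be a finite-dimensional unitary representation of $\Gamma$, with character $\chi_\rr$. For $\Re s>\delta$ put
\[
L_\Gamma(s,\rr)=\prod_{[\gamma]}\prod_{k\ge0}\det\bigl(1-\rr(\gamma)e^{-(s+k)l(\gamma)}\bigr),
\]
where $[\gamma]$ runs over primitive conjugacy classes and $l(\gamma)$ is the translation length. This function is entire. If $\widetilde X=\widetilde\Gamma\backslash\hh$ is a finite cover of $X$ and $\rr$ is the permutation representation on $\Gamma/\widetilde\Gamma$, then $L_\Gamma(s,\rr)$ is the Selberg zeta function of $\widetilde X$ \cite{FP}. Its zeros in $\{\Re s>0\}$ are then the resonances of $\widetilde X$, with multiplicities (\cite{PaPe}, \cite[Theorem 10.1]{Bo}).

Our first result is a substitute for a symmetry $s\mapsto\delta-s$ near $s=\delta/2$. Let $\gamma_1,\dots,\gamma_{2m}$ be Schottky generators of $\Gamma$ together with their inverses. Let $P$ be the topological pressure (see \S2), and set $\nu=-P'(\delta)>0$. The trace and Hilbert--Schmidt norms are denoted by $\|\cdot\|_1$ and $\|\cdot\|_2$.

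\begin{thm}\label{FE}
There are a function $\Phi(x)$ and trace class operators $\mathcal T_1(x),\dots,\mathcal T_{2m}(x)$ on a Hilbert space, holomorphic on a disc $|x|\le r_0$ and independent of $\rr$, with the following properties.
\begin{enumerate}
\item For every finite-dimensional unitary representation $\rr$,
\[
L_\Gamma(\hd+x,\rr)=e^{\Phi(x)\dim\rr}\det\Bigl(1-\sum_a\mathcal T_a(x)\otimes\rr(\gamma_a)\Bigr).
\]
\item $\Phi(x)=\kappa x^3+O(x^4)$, where $\kappa=\kappa(\Gamma)>0$ is given by \eqref{kappa}.
\item $\mathcal T_a\mathcal T_b=0$ if $\gamma_a\gamma_b=1$, and there is $C>0$ such that for all $k\ge1$,
\[
\sum_{a_1,\dots,a_k}\|\mathcal T_{a_1}(x)\cdots\mathcal T_{a_k}(x)\|_2^2\le Ce^{k(2\nu\Re x+C|x|^2)}.
\]
\end{enumerate}
\end{thm}

The point is the sign in (3). For the usual transfer operator the corresponding sum decays to the right of $\delta/2$, whereas this one decays to the left. We give two applications.

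\subsection{Arbitrary covers}
The following is an Alon--Boppana theorem for resonances. Nothing is assumed about the cover, which need not be Galois.

\begin{thm}\label{AB}
For every $h>0$ there is $C=C(\Gamma,h)>0$ such that, for every cover $\widetilde X\to X$ of finite degree $n$ and every $0<\eps\le1/2$,
\[
\#\,\Rs_{\widetilde X}\cap\bigl\{\hd-\eps\le\Re s\le\delta,\ |\Im s|\le h\bigr\}\ \ge\ \eps^{C/\eps}\,n .
\]
\end{thm}

\begin{itemize}
\item By \cite{CMN}, $\delta/2$ cannot be replaced by a larger number. Conversely, Theorem \ref{AB} proves the optimality conjectured in \cite{MN2}. For a random cover, the largest real part of a new resonance in $\{|\Im s|\le h\}$ therefore tends to $\delta/2$ in probability.
\item The order of growth in $n$ is also sharp, since a fixed compact set contains $O(n)$ resonances \cite{PS}.
\item Taking $\eps=2C\log\log n/\log n$, we see that every cover of large degree has at least $\sqrt n$ resonances with $|\Im s|\le h$ and $\Re s\ge\delta/2-2C\log\log n/\log n$.
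\end{itemize}

The proof compares two bounds. If there are few resonances in the rectangle, positivity of the Euler product forces $\widetilde X$ to have few short closed geodesics, and $n^{-1}\log|L_\Gamma(s,\rr)|$ is then almost zero at some real point to the left of $\delta/2$. Theorem \ref{FE} shows that it is at most about $\kappa(s-\delta/2)^3$ there, which is negative.

The idea of contradicting the absence of spectrum by an upper bound on a log-determinant is taken from McKenzie's Alon--Boppana bound for non-backtracking matrices of locally tree-like graphs \cite{McK}. His proof relies on the Ihara--Bass formula and on a scalar recursion on the limiting tree, and Theorem \ref{FE} takes the place of these. A related optimality question, for Pollicott--Ruelle resonances of closed surfaces, is discussed by Moy \cite{Moy}.

\subsection{Congruence subgroups}
Suppose that $\Gamma$ is a free subgroup of $SL_2(\Z)$, identified with its image in $PSL_2(\R)$. Let $\Gamma(q)$ be the kernel of reduction modulo $q$, and put $X_q=\Gamma(q)\backslash\hh$ and $n_q=[\Gamma:\Gamma(q)]$. For large primes $p$ one has $\Gamma/\Gamma(p)=SL_2(\Fp)$ \cite{Ga}, so that $n_p\sim p^3$.

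For $\delta>3/4$ and $p$ large, \cite[Theorem 1.4]{JNS} produces $(p-1)/2$ resonances of $X_p$ with
\[
\Re s\ge\delta-\tfrac34-\eps,\qquad|\Im s|\le(\log\log p)^{1+\eps}.
\]
Soares \cite{So} extended this to $\delta>1/2$ and to levels $q$ coprime to a fixed integer, with the count $q^{4\delta-2-\eps}$. We obtain the following, for all values of $\delta$.

\begin{thm}\label{cong}
Let $N_q(r)=\#\,\Rs_{X_q}\cap\{|s-\hd|<r\}$.
\begin{enumerate}
\item There is $c>0$ such that for each $r\in(0,1)$ and all large $q$ we have $N_q(r)\ge c\,r^3n_q$.
\item If $r_q\to0$ and $r_q\log q/\log\log q\to\infty$, then $N_q(r_q)\sim\dfrac{\kappa}{\pi}\,r_q^3\,n_q$.
\item For prime levels $p$, both statements hold for the zeros of $L_\Gamma(s,\rr)$, with $\dim\rr$ in place of $n_q$, uniformly over all non-trivial irreducible representations $\rr$ of $SL_2(\Fp)$.
\end{enumerate}
\end{thm}

This is a special case of an equidistribution theorem that involves no arithmetic.

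\begin{thm}\label{local}
Let $\rr_j$ be finite-dimensional unitary representations of $\Gamma$, and let $T_j\to\infty$ be such that
\begin{equation}\label{hyp}
|\chi_{\rr_j}(\gamma)|\le e^{-T_j}\dim\rr_j\qquad\text{whenever }\gamma\ne1\text{ and }l(\gamma)\le T_j .
\end{equation}
If $r_j\to0$ and $r_jT_j/\log T_j\to\infty$, then for every compactly supported continuous function $\varphi$ on $\C$,
\[
\lim_{j\to\infty}\frac1{r_j^3\dim\rr_j}\sum_{L_\Gamma(s,\rr_j)=0}\varphi\Bigl(\frac{s-\delta/2}{r_j}\Bigr)=\frac{3\kappa}{2\pi}\int_\R\varphi(it)\,t^2\,dt .
\]
Moreover, if $N_j(r)$ is the number of zeros of $L_\Gamma(s,\rr_j)$ in $\{|s-\hd|<r\}$, then
\begin{equation}\label{fixedr}
\lim_{r\to0}\ \limsup_{j\to\infty}\ \Bigl|\frac{N_j(r)}{r^3\dim\rr_j}-\frac\kappa\pi\Bigr|=0 .
\end{equation}
\end{thm}

\begin{itemize}
\item A sequence $T_j$ as in \eqref{hyp} exists as soon as $\chi_{\rr_j}(\gamma)/\dim\rr_j\to0$ for each $\gamma\neq1$. For covers this is Benjamini--Schramm convergence to the plane.
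\item At these scales the resonances concentrate on the line $\{\Re s=\delta/2\}$. Their density vanishes quadratically at $\delta/2$, like the Plancherel density $t\tanh\pi t$ at $s=1/2$ for compact surfaces.
\item The argument of \cite{JNS} finds a zero of at least one $L$-function of $SL_2(\Fp)$. Theorem \ref{cong} finds $\gg p$ zeros of every non-trivial one.
\end{itemize}

For the proof, we bound $\log|L_\Gamma|$ from above on each side of the critical line, by the Euler product on the right and by Theorem \ref{FE} on the left. Subharmonicity then shows that both bounds are attained.

\section{A symmetric form of the transfer operator}

In what follows, $C$ and $c$ are positive constants that may change from line to line. They never depend on the representation or on the cover.

\subsection{Schottky coding}
Every $\Gamma$ as above is a Schottky group. The letters are $a\in\{1,\dots,2m\}$, with $m\geq 2$, and $\bar a=a+m \bmod 2m$. After a conjugation, there are open discs $\D_a\subset\C$ with real centres and disjoint closures such that
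\[
\gamma_a(\D_a)=\widehat\C\setminus\overline{\D_{\bar a}},\qquad\gamma_{\bar a}=\gamma_a^{-1}.
\]
For a word $\alpha=\alpha_1\cdots\alpha_k$ we write $|\alpha|=k$ and $\gamma_\alpha=\gamma_{\alpha_1}\cdots\gamma_{\alpha_k}$. Let $\W_k$ be the set of reduced words of length $k$, and $\W_k^b$ the subset where $\alpha_k\ne b$. Let $\Cy_k$ be the set of cyclically reduced words of length $k$, and $\Cy=\bigcup_{k\ge1}\Cy_k$. We put $l(\alpha)=l(\gamma_\alpha)$ and $d(\alpha)=\mathrm{dist}(i,\gamma_\alpha i)\geq l(\alpha)$.

We use the following standard facts, see \cite[Chapters 14, 15]{Bo}, \cite{MN1} and \cite{PP}.
\begin{enumerate}
\item[(F1)] If $\alpha\beta$ is reduced, then $d(\alpha\beta)=d(\alpha)+d(\beta)+O(1)$. If $\alpha\in\Cy$, then $l(\alpha)=d(\alpha)+O(1)$ and $l(\alpha)\asymp|\alpha|$. If $\alpha\in\W^b_k$, then $|\gamma_\alpha'|\asymp e^{-d(\alpha)}$ on $\D_b$.
\item[(F2)] The pressure $P(\sigma)$ is real analytic, with $P'<0$ and $P(\delta)=0$. For each letter $a$, and locally uniformly in $\sigma\in\R$,
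\[
\sum_{\alpha\in\W_k,\ \alpha_1=a}e^{-\sigma d(\alpha)}\asymp e^{kP(\sigma)} .
\]
\item[(F3)] For real $\sigma$, the function
\[
\Delta(z,\sigma)=\exp\Bigl(-\sum_{\alpha\in\Cy}\frac{z^{|\alpha|}}{|\alpha|}\,\frac{e^{-\sigma l(\alpha)}}{1-e^{-l(\alpha)}}\Bigr)
\]
extends to an entire function of $z$. Its only zero in $|z|\le e^{-P(\sigma)}$ is a simple zero at $e^{-P(\sigma)}$. This is the Ruelle--Perron--Frobenius theorem, since $\Delta$ is the Fredholm determinant of the usual transfer operator.
\item[(F4)] There is a finite measure $\mu$ with support $\Lambda$, the Patterson--Sullivan measure, such that $\mu(\gamma S)=\int_S|\gamma'|^\delta d\mu$ for all $\gamma\in\Gamma$ and all Borel sets $S\subset\Lambda$.
\end{enumerate}
Expanding the Euler product gives, for $\Re s>\delta$,
\begin{equation}\label{euler}
-\log L_\Gamma(s,\rr)=\sum_{\alpha\in\Cy}\frac{\chi_\rr(\gamma_\alpha)}{|\alpha|}\,\frac{e^{-sl(\alpha)}}{1-e^{-l(\alpha)}} .
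\end{equation}

\subsection{The operator $B(s)$}
Let $\iota(z)=1/z$. For $a\le m$ let $\phi_a$ be a real affine map from the unit disc onto $\D_a$, and put $\phi_{\bar a}=\gamma_a\phi_a\iota$. For every letter $a$, the real M\"obius map $\phi_a$ then sends the unit disc onto $\D_a$, and $\gamma_a\phi_a=\phi_{\bar a}\iota$. Fix $R>1$ such that the sets $\phi_a(\{|z|\le R^2\})$ are disjoint and bounded. For $a\ne b$, the map
\[
\psi_{ab}=\iota\phi_a^{-1}\phi_b=\phi_{\bar a}^{-1}\gamma_a\phi_b
\]
sends $\{|w|\le R^2\}$ into $\{|w|<R^{-2}\}$.

Let $\Re s>0$. Define $c_j(s)$, holomorphic in $s$ and positive for real $s$, by $(1-z)^{-2s}=\sum_{j\ge0}c_j(s)^2z^j$. Thus $c_j^2=\Gamma(2s+j)/(\Gamma(2s)j!)$, and $|c_j|^{\pm1}$ grows at most polynomially in $j$, locally uniformly in $s$. For $w\in(-1,1)$ put $e(w)=(c_jw^j)_{j\ge0}\in\ell^2$. These vectors span a dense subspace. For the bilinear pairing $(u,v)=\sum u_jv_j$ we have $(e(z),e(w))=(1-zw)^{-2s}$.

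\begin{lem}\label{comp}
Let $\psi$ be a real M\"obius map sending $\{|w|\le R^2\}$ into $\{|w|<R^{-2}\}$, and let $w_0$ be its fixed point in the unit disc. There is a unique bounded operator $U_\psi$ on $\ell^2$ with
\[
U_\psi\, e(w)=|\psi'(w)|^s\,e(\psi(w)),\qquad -1<w<1 .
\]
It is of trace class, holomorphic in $s$, and real for real $s$. Uniformly in $\psi$ and locally uniformly in $s$,
\[
\|U_\psi\|_1\le C|\psi'(0)|^{\Re s},\qquad\text{and}\qquad \tr U_\psi=\frac{|\psi'(w_0)|^s}{1-\psi'(w_0)} .
\]
\end{lem}

\begin{proof}
The pole $w_\infty$ of $\psi$ satisfies $|w_\infty|>R^2$. So $|\psi'|^s$ has the holomorphic extension $g(w)=|\psi'(0)|^s(1-w/w_\infty)^{-2s}$, which is $O(|\psi'(0)|^{\Re s})$ on $|w|\le R$. Define the entry $U_\psi(i,j)$ as $c_i/c_j$ times the coefficient of $w^j$ in $g(w)\psi(w)^i$. By Cauchy's estimate,
\[
|U_\psi(i,j)|\le C|\psi'(0)|^{\Re s}\,|c_i/c_j|\,R^{-2i-j}.
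\]
Summing over $i$ and $j$ bounds the trace norm, and the required identity holds by construction. The sum of the diagonal entries is $\frac1{2\pi i}\oint_{|w|=1}g(w)(w-\psi(w))^{-1}dw$, which is the residue at $w_0$.
\end{proof}

By uniqueness, $U_{\psi_1\psi_2}=U_{\psi_1}U_{\psi_2}$. On $\mathcal H=\bigoplus_a\ell^2$ we define $B(s)$ by its blocks: $B_{aa}=0$, and $B_{ab}=U_{\psi_{ab}}$ for $a\ne b$. The M\"obius invariance of $|dz||dw|/(z-w)^2$ gives
\begin{equation}\label{kernel}
(e(z),B_{ab}\,e(w))=\Bigl(\frac{|\psi_{ab}'(w)|}{(1-z\psi_{ab}(w))^2}\Bigr)^s=\Bigl(\frac{|\phi_a'(z)|\,|\phi_b'(w)|}{(\phi_a(z)-\phi_b(w))^2}\Bigr)^s .
\end{equation}
Hence \emph{$B(s)$ is equal to its transpose}. In particular it is self-adjoint for real $s$.

\subsection{The determinant identity}
Define an involution $J$ of $\mathcal H$ by $(Ju)_{\bar a}=u_a$. If $\rr$ acts on $V$, define an involution $J_\rr$ of $\mathcal H\otimes V$ by $(J_\rr u)_{\bar a}=\rr(\gamma_a)u_a$. Operators on $\mathcal H$ also act on $\mathcal H\otimes V$, through the first factor.

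Call an operator $A$ on $\mathcal H$ \emph{off-diagonal} if $A_{aa}=0$ for all $a$. For such an $A$ and $\alpha\in\W_k^b$, put
\[
A_{\alpha,b}=A_{\alpha_1\bar\alpha_2}A_{\alpha_2\bar\alpha_3}\cdots A_{\alpha_{k-1}\bar\alpha_k}A_{\alpha_kb}.
\]
Multiplying blocks, we find for $A$ of trace class
\begin{equation}\label{powers}
\bigl((J_\rr A)^k\bigr)_{\bar ab}=\sum_{\alpha\in\W_k^b,\ \alpha_1=a}A_{\alpha,b}\otimes\rr(\gamma_\alpha),\qquad
\tr(J_\rr A)^k=\sum_{\alpha\in\Cy_k}\chi_\rr(\gamma_\alpha)\tr A_{\alpha,\bar\alpha_1}.
\end{equation}
We have $B_{\alpha,b}=U_\psi$ with $\psi=\phi_{\bar\alpha_1}^{-1}\gamma_\alpha\phi_b$. So Lemma \ref{comp} and (F1) give
\begin{equation}\label{Bword}
\|B_{\alpha,b}(s)\|_1\le Ce^{-d(\alpha)\Re s},\qquad\tr B_{\alpha,\bar\alpha_1}(s)=\frac{e^{-sl(\alpha)}}{1-e^{-l(\alpha)}}\quad(\alpha\in\Cy),
\end{equation}
with $C$ locally uniform in $s$. Therefore $\log\det(1-zJ_\rr B(s))$ is given by a power series in $z$ that converges at $z=1$ when $\Re s>\delta$. Comparing it with \eqref{euler} and continuing analytically, we obtain
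\begin{equation}\label{det}
L_\Gamma(s,\rr)=\det(1-J_\rr B(s)),\qquad\Re s>0 .
\end{equation}

\section{A local functional equation}

In this section we prove Theorem \ref{FE}. We write $B_x=B(\hd+x)$, and a dot denotes the derivative at $x=0$. Let $E(A)$ be the block-diagonal part of an operator $A$. Let $\Sp$ be the Hilbert space of block-diagonal Hilbert--Schmidt operators on $\mathcal H$, and for $Y\in\Sp$ put $\widehat Y=JYJ$.

\subsection{A change of gauge}
\begin{lem}\label{gauge}
Let $Y\in\Sp$ have small trace norm, and put $A=(B_x+\widehat Y)(1+YB_x)^{-1}$. Then for every $\rr$,
\[
\det(1-J_\rr B_x)=\Bigl(\frac{\det(1+YB_x)}{\det(1-YJ)}\Bigr)^{\dim\rr}\det(1-J_\rr A).
\]
\end{lem}

\begin{proof}
Since $J_\rr\widehat Y=YJ_\rr$, we have
\[
(1-J_\rr A)(1+YB_x)=1+YB_x-J_\rr B_x-YJ_\rr=(1-YJ_\rr)(1-J_\rr B_x).
\]
The odd powers of $YJ_\rr$ have trace zero, and $(YJ_\rr)^2=Y\widehat Y\otimes1$. Hence $\det(1-YJ_\rr)=\det(1-YJ)^{\dim\rr}$. Now take determinants.
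\end{proof}

We look for $Y\ne0$ such that $A$ is again off-diagonal. On graphs, conditions of this kind are the fixed point equations of Gaussian belief propagation, and related determinant identities appear in \cite{JCC,WF}. Our solution will bifurcate from $Y=0$ at $x=0$, with an exchange of stability in the sense of Crandall and Rabinowitz \cite{CR}.

\subsection{The second moment operator}
For trace class operators $A,A'$, define an operator $M[A,A']$ on $\Sp$ by
\[
M[A,A']\,Y=JE(AYA')J,\qquad\text{and put}\qquad M_x=M[B_x,B_x].
\]
We equip $\Sp$ with the symmetric bilinear form $\langle Y,Y'\rangle=\tr(\widehat YY')$. Then
\begin{equation}\label{pair}
\langle Y,JE(S)J\rangle=\tr(YS)
\end{equation}
for every trace class $S$. In particular $\langle Y,M_xY'\rangle=\tr(YB_xY'B_x)$, so $M_x$ is symmetric for this form.

We need two integrals, both taken over points of $\Lambda$ that lie in pairwise different discs $\D_a$:
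\[
\I_2=\iint\frac{d\mu(\xi_1)d\mu(\xi_2)}{|\xi_1-\xi_2|^{2\delta}},\qquad
\I_3=\iiint\frac{d\mu(\xi_1)d\mu(\xi_2)d\mu(\xi_3)}{|\xi_1-\xi_2|^\delta|\xi_2-\xi_3|^\delta|\xi_3-\xi_1|^\delta}.
\]
They are finite. They are positive because there are at least four discs, each of positive measure. The constant in our theorems is
\begin{equation}\label{kappa}
\kappa=\frac43\,\frac{(\nu\,\I_2)^3}{\I_3^{\,2}} .
\end{equation}

\begin{lem}\label{second}
For real $x>-\delta/2$, the number $e^{P(\delta+2x)}$ is an algebraically simple eigenvalue of $M_x$, and all other eigenvalues have smaller modulus. There is a real symmetric trace class operator $Q\in\Sp$ with
\[
M_0Q=Q,\qquad\langle Q,Q\rangle=\I_2,\qquad\tr(B_0Q)^3=\I_3 .
\]
\end{lem}

\begin{proof}
Since $B_x$ is symmetric, $(M_xY)_{\bar a}=\sum_bB_{ab}Y_bB_{ab}^{T}$. So $M_x$ is the trace class operator on $\bigoplus_a\ell^2\otimes\ell^2$ whose $(\bar a,b)$ block is $B_{ab}\otimes B_{ab}$. With $\sigma=\delta+2x$, we get from \eqref{Bword}
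\[
\tr M_x^k=\sum_{\alpha\in\Cy_k}\frac{e^{-\sigma l(\alpha)}}{(1-e^{-l(\alpha)})^2}
=\sum_{\alpha\in\Cy_k}\frac{e^{-\sigma l(\alpha)}}{1-e^{-l(\alpha)}}+O\bigl(e^{kP(\sigma+1)}\bigr).
\]
Thus on $|z|<e^{-P(\sigma+1)}$, the function $\det(1-zM_x)$ is the product of $\Delta(z,\sigma)$ and a holomorphic function without zeros. The first claim follows from (F3).

Now take $s=\delta/2$. For $\xi\in\Lambda\cap\D_a$ put $v(\xi)=|(\phi_a^{-1})'(\xi)|^{s}e(\phi_a^{-1}\xi)\in\ell^2$, and let
\[
Q_a=\int_{\Lambda\cap\D_a}v(\xi)v(\xi)^T\,d\mu(\xi).
\]
If $\xi\in\D_b$ and $b\ne a$, the chain rule gives $B_{ab}v(\xi)=|\gamma_a'(\xi)|^{s}v(\gamma_a\xi)$. Since $\gamma_a$ maps $\Lambda\setminus\D_a$ onto $\Lambda\cap\D_{\bar a}$, (F4) yields
\[
(M_0Q)_{\bar a}=\int_{\Lambda\setminus\D_a}v(\gamma_a\xi)v(\gamma_a\xi)^T|\gamma_a'(\xi)|^\delta d\mu(\xi)=Q_{\bar a}.
\]
By \eqref{kernel}, $(v(\xi),B_{ab}v(\xi'))=|\xi-\xi'|^{-\delta}$ for $\xi\in\D_a$, $\xi'\in\D_b$ and $a\neq b$. Hence $\langle Q,Q\rangle=\langle Q,M_0Q\rangle=\tr(B_0Q)^2=\I_2$, and likewise $\tr(B_0Q)^3=\I_3$.
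\end{proof}

By symmetry, $\langle Q,\cdot\rangle$ is a left eigenvector of $M_0$. So $1-M_0$ maps $\Sp$ onto
\[
\Sp_0=\{W\in\Sp:\langle Q,W\rangle=0\}
\]
and is invertible on $\Sp_0$. By perturbation theory for a simple dominant eigenvalue, any operator $N$ close to $M_0$ has a leading eigenvalue $\lambda(N)$ with
\begin{equation}\label{pert}
\lambda(N)=1+\frac{\langle Q,(N-M_0)Q\rangle}{\I_2}+O(\|N-M_0\|^2),\qquad\|N^k\|\le C|\lambda(N)|^k .
\end{equation}
Taking $N=M_x$ with $x$ real, we find
\begin{equation}\label{Mdot}
\langle Q,\dot MQ\rangle=2\tr(Q\dot BQB_0)=-2\nu\I_2 .
\end{equation}

\subsection{Proof of Theorem \ref{FE}}
\emph{Construction of $Y$.} Let $G=B_x(1+YB_x)^{-1}$. The operator of Lemma \ref{gauge} is $A=\widehat Y+(1-\widehat YY)G$. It is off-diagonal if and only if
\begin{equation}\label{BP}
F(x,Y):=Y+(1-Y\widehat Y)\,JE(G)J=0 .
\end{equation}
The map $F$ is holomorphic from a neighbourhood of $0$ in $\C\times\Sp$ to $\Sp$. Since $E(B_x)=0$,
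\[
F(x,Y)=Y-M_xY+JE(B_xYB_xYB_x)J+O(\|Y\|_2^3).
\]
Substitute $Y=xtQ+x^2W$, with $t\in\C$ and $W\in\Sp_0$. As $M_0Q=Q$, the map $x^{-2}F$ extends holomorphically to $x=0$, where it equals
\begin{equation}\label{reduced}
(1-M_0)W-t\dot MQ+t^2JE(B_0QB_0QB_0)J .
\end{equation}
By \eqref{pair} and \eqref{Mdot}, the pairing of \eqref{reduced} with $Q$ is $2\nu\I_2t+\I_3t^2$. This polynomial has the simple root
\[
t_0=-2\nu\I_2/\I_3 .
\]
For $t=t_0$ there is a unique $W_0\in\Sp_0$ at which \eqref{reduced} vanishes. The derivative of \eqref{reduced} in $(t,W)$ at $(t_0,W_0)$ is invertible, because the root is simple and $1-M_0$ is invertible on $\Sp_0$. The implicit function theorem gives a holomorphic solution of \eqref{BP} of the form
\[
Y(x)=t_0xQ+O(x^2).
\]
Since $G$ is holomorphic in trace norm, \eqref{BP} shows that $Y(x)$ is too.

Let $A(x)$ be the resulting off-diagonal operator, and let $\Pi_a$ be the projection onto the $a$-th summand of $\mathcal H$. Put
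\[
\mathcal T_a(x)=J\Pi_aA(x),\qquad\Phi(x)=\log\det(1+Y(x)B_x)-\log\det(1-Y(x)J).
\]
Then $J_\rr A=\sum_a\mathcal T_a\otimes\rr(\gamma_a)$, and claim (1) follows from \eqref{det} and Lemma \ref{gauge}.

\emph{Claim (2).} The operators $YB_x$, $YJ$ and $(YJ)^3$ are off-diagonal, so they have trace zero. Expanding the logarithms gives
\[
\Phi(x)=\tfrac12\langle Y,(1-M_x)Y\rangle+\tfrac13\tr(YB_x)^3+O(x^4).
\]
The symmetric operator $1-M_0$ kills $Q$, so $\langle Y,(1-M_0)Y\rangle=O(x^4)$. With \eqref{Mdot} we get
\[
\Phi(x)=\bigl(\nu\I_2t_0^2+\tfrac13\I_3t_0^3\bigr)x^3+O(x^4)=\tfrac13\nu\I_2t_0^2\,x^3+O(x^4)=\kappa x^3+O(x^4).
\]

\emph{Claim (3).} We have $\mathcal T_a\mathcal T_{\bar a}=J\Pi_aA\Pi_aJA=0$. Let $N=M[A(x),A(x)^*]$. The sum in (3) equals
\begin{equation}\label{HSsum}
\sum_b\sum_{\alpha\in\W_k^b}\|A_{\alpha,b}(x)\|_2^2=\tr N^k(1).
\end{equation}
The map $N$ sends bounded operators boundedly to trace class ones, so \eqref{HSsum} is at most $C\|N^{k-2}\|$ for $k\ge2$, and is bounded for $k=1$. Next, $A(x)=B_0+x\dot A+O(x^2)$, where
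\[
\dot A=\dot B+t_0(\widehat Q-B_0QB_0)
\]
is self-adjoint. Hence $N=M_0+xM[\dot A,B_0]+\bar xM[B_0,\dot A]+O(|x|^2)$. Since $\tr(Q\widehat QQB_0)=0$,
\[
\langle Q,M[\dot A,B_0]Q\rangle=\langle Q,M[B_0,\dot A]Q\rangle=\tr(Q\dot AQB_0)=-\nu\I_2-t_0\I_3=\nu\I_2 .
\]
By \eqref{pert}, $\lambda(N)=1+2\nu\Re x+O(|x|^2)$, and (3) follows. \qed

\section{Upper bounds for $L$-functions}

Let $\rr$ be a unitary representation of dimension $n$. We put
\[
f(x)=\frac1n\log|L_\Gamma(\hd+x,\rr)|,\qquad\theta(\alpha)=\frac{|\chi_\rr(\gamma_\alpha)|}{n},\qquad
\Theta(k)=\sum_{\alpha\in\Cy,\ |\alpha|\le k}\theta(\alpha)e^{-\delta l(\alpha)/2}.
\]
For a cover, $\Theta(k)$ is a weighted density of short closed geodesics. By \eqref{det},
\begin{equation}\label{trivial}
f(x)\le\|B_x\|_1\le C\qquad\text{on compact subsets of }\{\Re x>-\hd\}.
\end{equation}
The following bounds are much stronger when $\Theta$ is small.

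\begin{propo}\label{upper}
For all $\rr$ and all $k\ge1$,
\begin{align}
f(x)&\le Ck^2\bigl(e^{kP(\delta+2\Re x)}+\Theta(2k)\bigr)&&(\Re x\ge0,\ |x|\le2),\label{right}\\
f(x)&\le\Re\Phi(x)+Ck^2\bigl(e^{k(2\nu\Re x+C|x|^2)}+e^{Ck|x|}\Theta(2k)\bigr)&&(|x|\le r_0).\label{left}
\end{align}
\end{propo}

Both follow from one estimate.

\begin{lem}\label{weier}
Let $A$ be off-diagonal and of trace class. Let $K\ge1$ be such that $\|A_{\alpha,b}\|_1\le Ke^{-\delta d(\alpha)/2}$ for all $b$ and all $\alpha\in\W_j^b$ with $1\le j\le2k$. Then
\[
\frac1n\log|\det(1-J_\rr A)|\le8k\sum_b\sum_{\alpha\in\W_k^b}\|A_{\alpha,b}\|_2^2+Ck^2K^2\,\Theta(2k).
\]
\end{lem}

\begin{proof}
For $q\ge2$ and $\lambda\in\C$ we have
\[
\log|1-\lambda|+\Re\sum_{1\le j<q}\frac{\lambda^j}{j}\le4q|\lambda|^q .
\]
Indeed, if $|\lambda|\le1-1/q$, the tail of the logarithmic series is at most $|\lambda|^q$. Otherwise $|\lambda|^j\le4|\lambda|^q$ for all $j\le q$, and we use $\log|1-\lambda|\le|\lambda|$. Take $q=2k$ and sum over the eigenvalues of $J_\rr A$. Lidskii's theorem and Weyl's inequality \cite{Si} give
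\[
\log|\det(1-J_\rr A)|\le\sum_{1\le j<2k}|\tr(J_\rr A)^j|+8k\|(J_\rr A)^k\|_2^2 .
\]
By \eqref{powers}, the first sum is at most $nK\Theta(2k)$, and
\[
\|(J_\rr A)^k\|_2^2\le\sum_b\sum_{\alpha,\beta\in\W_k^b}\|A_{\alpha,b}\|_2\|A_{\beta,b}\|_2\,|\chi_\rr(\gamma_\alpha\gamma_\beta^{-1})| .
\]
The terms $\alpha=\beta$ give the first term of the lemma.

If $\alpha\ne\beta$, write $\alpha=u\alpha'w$ and $\beta=u\beta'w$, where $\alpha'$ and $\beta'$ have different first letters and different last letters. The word $g=\alpha'\beta'^{-1}$ is cyclically reduced, has length at most $2k$, and determines $\alpha'$ and $\beta'$. The element $\gamma_g$ is conjugate to $\gamma_\alpha\gamma_\beta^{-1}$. By (F1), the corresponding term is at most
\[
CnK^2\,e^{-\delta d(u)}e^{-\delta d(w)}\,\theta(g)e^{-\delta l(g)/2}.
\]
For fixed $g$, the number $|u|+|w|$ is fixed, so the sum of $e^{-\delta d(u)-\delta d(w)}$ is $O(k)$ by (F2). Summing over $g$ finishes the proof.
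\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
For \eqref{right}, apply the lemma to $B_x$ and use \eqref{Bword} and (F2).

For \eqref{left}, expand the product $A_{\alpha,b}(x)$ by writing $A(x)=B_0+(A(x)-B_0)$ in each factor. A term with $j$ factors of the second kind contains at most $j+1$ runs of factors of the first kind. We bound each run by \eqref{Bword}. By the triangle inequality, the values of $d$ on the runs add up to at least $d(\alpha)-Cj$. So the term has trace norm at most $C(C|x|)^je^{-\delta d(\alpha)/2}$, and summing gives
\[
\|A_{\alpha,b}(x)\|_1\le C(1+C|x|)^{|\alpha|}e^{-\delta d(\alpha)/2}.
\]
Now apply the lemma to $A(x)$ with $K=Ce^{Ck|x|}$, and use Theorem \ref{FE} and \eqref{HSsum}.
\end{proof}

\section{Resonances of arbitrary covers}

In this section we prove Theorem \ref{AB}. Here $\rr$ is the permutation representation on $\Omega=\Gamma/\widetilde\Gamma$, so $\theta(\alpha)$ is the proportion of points of $\Omega$ fixed by $\gamma_\alpha$.

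\subsection{Short geodesics produce long ones}
We join two short loops by a long path. A similar use of conjugation lies behind the lower bound $\delta/2$ for the critical exponents of normal and invariant random subgroups, see \cite{GL}.

\begin{lem}\label{loops}
There is an integer $C_0\ge2$ such that for all covers and all $K\ge1$,
\[
\Theta(K)^2\le CK^2\bigl(\Theta(C_0K)-\Theta(K)\bigr)+Ce^{-K}.
\]
\end{lem}

\begin{proof}
Give $\Omega$ the uniform probability measure. For letters $a,b$, let $\mathcal E$ be the set of words of $\Cy$ of length at most $K$ that begin with $a$ and end with $b$. Put
\[
F(y)=\sum_{\alpha\in\mathcal E,\ \gamma_\alpha y=y}e^{-\delta d(\alpha)/2},\qquad y\in\Omega .
\]
Then $0\le F\le(2m)^K$. By (F1) we can choose $a,b$ so that the mean of $F$ is at least $c\,\Theta(K)$.

Fix a letter $a_0\notin\{a,\bar b\}$, and let $N$ be a large fixed multiple of $K$. On the reduced words $u$ of length $2N$ that begin with $a_0$, let $\pi(u)$ be the probability proportional to $e^{-\delta d(u)}$. By (F2), $\pi(u)\le Ce^{-\delta d(u)}$. The $L^2$ norm of a function is at least its mean, so
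\begin{equation}\label{posdef}
c\,\Theta(K)^2\le\Bigl\|\sum_u\pi(u)\rr(\gamma_u)^{-1}F\Bigr\|^2=\sum_{u,u'}\pi(u)\pi(u')\,\langle F,\rr(\gamma_u\gamma_{u'}^{-1})F\rangle_{L^2(\Omega)} .
\end{equation}
By (F1) and (F2), the pairs $(u,u')$ that share their last $N$ letters have total weight at most $Ce^{NP(2\delta)}$. They contribute at most $C(2m)^{2K}e^{NP(2\delta)}$, which is $O(e^{-K})$ once $N/K$ is large enough.

For any other pair, let $w$ be the reduced form of $uu'^{-1}$. It begins with $a_0$, ends with $\bar a_0$, and satisfies $2N<|w|\le4N$. The pairs that give the same $w$ differ only in their common suffix $t$, whose length is determined by $w$. Their total weight is at most $Ce^{-\delta d(w)}\sum_te^{-2\delta d(t)}\le Ce^{-\delta d(w)}$.

If $\gamma_\alpha$ fixes $y$ and $\gamma_{\alpha'}$ fixes $\gamma_w^{-1}y$, then the word $g=\alpha w\alpha'w^{-1}$ fixes $y$. Also $l(g)\le d(\alpha)+d(\alpha')+2d(w)$. Therefore
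\[
e^{-\delta d(w)}\langle F,\rr(\gamma_w)F\rangle_{L^2(\Omega)}\le\sum_{\alpha,\alpha'\in\mathcal E}\theta(g)e^{-\delta l(g)/2}.
\]
By the choice of $a_0$, the word $g$ is cyclically reduced, and $K<|g|\le8N+2K$. Each $g$ comes from at most $K^2$ triples $(\alpha,w,\alpha')$, because $g$, $|\alpha|$ and $|\alpha'|$ determine the triple. Inserting this into \eqref{posdef} proves the lemma with $C_0=8N/K+2$.
\end{proof}

\subsection{Proof of Theorem \ref{AB}}
Constants may now depend on $h$, but not on the parameters $\eps$ and $K$ below. The first two steps are a quantitative form of Landau's theorem on Dirichlet series with positive coefficients.

\emph{Step 1: a change of variable.} Let $\tau=\tanh(\pi/h)$ and
\[
\omega(z)=\frac h\pi\log\frac{1+\tau z}{1-\tau z},\qquad D(z)=L_\Gamma\bigl(\hd+2-\omega(z),\rr\bigr).
\]
On $|z|<1/\tau$ the map $\omega$ is injective and satisfies $|\Im\omega|<h$. Its Taylor coefficients are non-negative, and $\omega(1)=2$. Define $\rho\in(0,1)$ by $\omega(\rho)=1$. Since $\delta/2+1>\delta$, the function $D$ has no zero in $|z|\le\rho$. Write $-n^{-1}\log D(z)=\sum_{j\ge0}b_jz^j$ there. By \eqref{euler},
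\begin{equation}\label{bj}
b_j=\sum_{\alpha\in\Cy}\frac{\theta(\alpha)e^{-\delta l(\alpha)/2}}{|\alpha|(1-e^{-l(\alpha)})}\,p_j(l(\alpha)),\qquad\text{where}\quad\sum_{j\ge0}p_j(l)z^j=e^{l(\omega(z)-2)} .
\end{equation}
The numbers $p_j(l)$ form a probability distribution in $j$, with mean $\omega'(1)l$ and variance $O(l)$. By Chebyshev's inequality and (F1), there are $0<c_1<1<C_1$ such that for all large $K$,
\begin{equation}\label{cheb}
\sum_{c_1K\le j\le C_1K}p_j(l(\alpha))\ge\tfrac12\qquad\text{if }\alpha\in\Cy\text{ and }K<|\alpha|\le C_0K .
\end{equation}

Let $\eps>0$ be small and let $K\ge1/\eps$ be an integer. Call a zero $\zeta$ of $D$ \emph{inner} if $|\zeta|<e^{3\eps}$. Inner zeros correspond to resonances with $\Re s\ge\delta/2-C\eps$ and $|\Im s|\le h$. We assume that
\begin{equation}\label{few}
\text{$D$ has at most $e^{-K}\rho^{C_1K}n$ inner zeros,}
\end{equation}
and we will reach a contradiction for a suitable $K$.

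Fix $1<R_1<R_2<R_3<1/\tau$ with $\omega(R_3)<2+\delta/2$. We may assume $e^{3\eps}\le R_1$. We have $\log|D|\le Cn$ on $|z|\le R_3$ by \eqref{trivial}, and $|\log D(0)|\le Cn$ by \eqref{euler}. By Jensen's formula, $D$ has $O(n)$ zeros in $|z|<R_2$. Dividing by their Blaschke product for this disc and applying the Borel--Carath\'eodory inequality, we get
\[
D(z)=e^{nH(z)}\prod_{|\zeta|<R_2}(1-z/\zeta),\qquad|H(z)|\le C\quad\text{for }|z|\le R_1 .
\]
Write $b_j=b_j'+b_j''$, where $b_0''=0$ and $b_j''=(nj)^{-1}\sum_{\zeta\text{ inner}}\zeta^{-j}$ for $j\geq1$. Cauchy's estimate for $H$, the bound on the number of zeros, and \eqref{few} give
\begin{equation}\label{coef}
|b_j'|\le Ce^{-3\eps j}\quad(j\ge0),\qquad|b_j''|\le e^{-K}\quad(j\le C_1K).
\end{equation}
For $|z|<e^{3\eps}$ we then have
\begin{equation}\label{repr}
\frac1n\log|D(z)|=-\Re\sum_{j\ge0}b_j'z^j+\frac1n\sum_{\zeta\text{ inner}}\log|1-z/\zeta| .
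\end{equation}

\emph{Step 2: there are few short geodesics.} All terms of \eqref{bj} are non-negative. So \eqref{cheb} and \eqref{coef} give
\[
\Theta(C_0K)-\Theta(K)\le2C_0K\sum_{c_1K\le j\le C_1K}b_j\le CK^2e^{-2c_1\eps K}.
\]
By Lemma \ref{loops},
\begin{equation}\label{small}
\Theta(K)\le CK^2e^{-c_1\eps K}.
\end{equation}

\emph{Step 3: a lower bound for $f$.} Split \eqref{bj} at $|\alpha|=K$. For the long words use $p_j(l)\le\rho^{-j}e^{-l}$ and (F2). This gives
\[
b_j\le C\Theta(K)+C\rho^{-j}e^{KP(\delta/2+1)}.
\]
Fix $0<c_2\le c_1/2$ with $\rho^{-c_2}e^{P(\delta/2+1)}<1$. For small $\eps$ we get $|b_j'|\le CK^2e^{-c_1\eps K}$ when $j\le c_2K$. Using \eqref{coef} for the other $j$, we find
\[
\sum_{j\ge0}|b_j'|e^{\eps j}\le CK^3e^{-c_2\eps K}.
\]
For each inner zero $\zeta$, the mean of $\log|1-z/\zeta|$ over the real interval $[e^{\eps/2},e^\eps]$ is at least $-C\log(1/\eps)$. By \eqref{few} and \eqref{repr}, there is a point $z$ of this interval such that $x=2-\omega(z)$ satisfies
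\begin{equation}\label{lower}
-C\eps\le x\le-c\eps,\qquad f(x)\ge-CK^3e^{-c_2\eps K}.
\end{equation}

\emph{Step 4: the contradiction.} Apply \eqref{left} at this $x$ with $k=\lfloor c_3K\rfloor$. Here $0<c_3\le1/2$ is so small that the factor $e^{Ck|x|}$ is at most $e^{c_1\eps K/2}$. By \eqref{small} and Theorem \ref{FE}(2),
\[
f(x)\le-c\eps^3+CK^4e^{-c_4\eps K}
\]
for some $0<c_4\le c_2$. Together with \eqref{lower}, this gives $\eps^3\le CK^4e^{-c_4\eps K}$. For small $\eps$ this is false when $K=\lceil8(c_4\eps)^{-1}\log(1/\eps)\rceil$. So \eqref{few} fails for this $K$, and there are at least $\eps^{C/\eps}n$ inner zeros.

Replacing $\eps$ by a fixed multiple of itself proves the theorem for all $\eps$ below some $\eps_0(\Gamma,h)$. The count increases with $\eps$, so the remaining range follows by enlarging $C$. \qed

\section{Equidistribution near $\delta/2$ and congruence subgroups}

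\subsection{Proof of Theorem \ref{local}}
We use the notation of \S4 for $\rr=\rr_j$, and we write $r=r_j$ and $k=\lfloor cT_j\rfloor$. If $c$ is small, then \eqref{hyp} and (F1) give
\[
\Theta(2k)\le(2m)^{2k+1}e^{-T_j}\le e^{-k}
\]
for large $j$. Since $rk/\log k\to\infty$, we have
\begin{equation}\label{negl}
k^2e^{-\eta rk}=o(r^5)\qquad\text{for every fixed }\eta>0 .
\end{equation}
Write $z=\sigma+it$, and define
\[
u_j(z)=r^{-3}f(rz),\qquad u(z)=\begin{cases}0&\text{if }\sigma\ge0,\\ \kappa\Re z^3=\kappa(\sigma^3-3\sigma t^2)&\text{if }\sigma\le0.\end{cases}
\]
The $u_j$ are subharmonic on $\C$, and $u$ is continuous. We show that $u_j\to u$ in $L^1_{\rm loc}(\C)$.

\emph{Step 1: $u_j\le u+o(1)$ uniformly on compact sets.} Fix $0<\eta<1$. On the disc $|z|\le r^{-1/8}$ we have $r|z|^2\to0$ and $r^{-3}\Phi(rz)=\kappa z^3+o(1)$. So Proposition \ref{upper} and \eqref{negl} give $u_j\le u+o(1)$, uniformly on the part of this disc where $|\sigma|\ge\eta$.

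Now consider the rectangle $|\sigma|\le\eta$, $|t|\le H$, with $H=r^{-1/8}/2$. On its vertical sides $u_j\le3\kappa\eta t^2+o(1)$. On its horizontal sides $u_j\le Cr^{-3}$, by \eqref{trivial}. The maximum principle gives, in the whole rectangle,
\[
u_j(z)\le3\kappa\eta(t^2-\sigma^2+\eta^2)+2Cr^{-3}\,\frac{\cos\sigma\cosh t}{\cosh H}+o(1).
\]
On a fixed compact set the right side is $O(\eta)+o(1)$. Letting $\eta\to0$ proves the claim.

\emph{Step 2: a lower bound on the right.} Let $\mathcal B=\{|x-1|<1-r/2\}$. By \eqref{right} and \eqref{negl}, $f\le\eps_j$ on $\mathcal B$ for some positive $\eps_j=o(r^5)$. By \eqref{euler} and (F2),
\[
|f(1)|\le C\Theta(2k)+Ce^{2kP(\delta/2+1)},
\]
so we may also assume $f(1)\ge-\eps_j$. The sub-mean inequality gives $\int_{\mathcal B}(\eps_j-f)\le2\pi\eps_j$, and hence $\int_{\mathcal B}|f|=o(r^5)$. Since $\mathcal B$ contains $\{|x-r|<r/2\}$, it follows that $u_j\to0$ in $L^1(\{|z-1|<1/2\})$.

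\emph{Step 3: identification of the limit.} By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}, every subsequence of $(u_j)$ has a further subsequence that converges in $L^1_{\rm loc}$ to a subharmonic function $v$. By Step 1, $v\le u$. By Step 2 and the maximum principle, $v=0$ on $\{\sigma>0\}$. Upper semicontinuity then gives $v(0)=0$.

On $\{\sigma<0\}$, the function $v-u$ is subharmonic and non-positive. Suppose that it is not identically zero. Then it is negative there, and so it is bounded away from zero on the circle $|z+1|=1/2$. The maximum principle gives
\[
v(z)-u(z)\le c\log|z+1|\qquad\text{for }\tfrac12<|z+1|<1,
\]
with some $c>0$. On a small circle $|z|=y$ we therefore have $v-u\le-cy/2$ on the arc $|\arg z-\pi|\le\pi/4$, and $v-u\le0$ elsewhere. The mean of $v$ on this circle is at most $\kappa y^3-cy/8$. This is negative for small $y$, which contradicts $v(0)=0$. Hence $v=u$ almost everywhere.

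\emph{Step 4: the zeros.} By the Poincar\'e--Lelong formula, $\frac1{2\pi}\Delta u_j$ is the rescaled counting measure in the statement. The function $u$ is harmonic off the imaginary axis, and $\partial_\sigma u$ jumps by $3\kappa t^2$ across it. So $\frac1{2\pi}\Delta u$ is the measure $\frac{3\kappa}{2\pi}t^2dt$ on that axis. Positive measures that converge as distributions converge against compactly supported continuous functions, which proves the first assertion.

The limit measure gives mass $\kappa/\pi$ to the unit disc and no mass to its boundary. Therefore
\begin{equation}\label{count}
N_j(r_j)\sim\frac\kappa\pi\,r_j^3\dim\rr_j .
\end{equation}
If \eqref{fixedr} failed, there would be $c>0$ and radii $r_i\to0$ such that, for each $i$, the absolute value in \eqref{fixedr} exceeds $c$ for infinitely many $j$. We could pick such indices $j_i\to\infty$ with $r_iT_{j_i}/\log T_{j_i}\to\infty$, and this would contradict \eqref{count}. \qed

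\subsection{Proof of Theorem \ref{cong}}
Let $q$ be large, and let $\gamma\in\Gamma\setminus\{1\}$ satisfy $l(\gamma)\le\frac13\log q$. Then
\[
2<|\tr\gamma|=2\cosh(l(\gamma)/2)<q-2,
\]
so $\tr\gamma\not\equiv\pm2\bmod q$. In particular $\gamma\notin\Gamma(q)$, and the permutation character of $\Gamma/\Gamma(q)$ vanishes at $\gamma$. Thus \eqref{hyp} holds with $T=\frac13\log q$. Claim (2) is \eqref{count}. Claim (1) follows from \eqref{fixedr} for small $r$, and then for all $r<1$ by monotonicity.

If $q=p$ is prime, the image of $\gamma$ in $SL_2(\Fp)$ has distinct eigenvalues, so its centralizer has order $p\pm1$. The orthogonality relations give $|\chi_\rr(\gamma)|^2\le p+1$ for every irreducible $\rr$. If $\rr$ is non-trivial, then $\dim\rr\ge(p-1)/2$ by a theorem of Frobenius. So for large $p$,
\[
\frac{|\chi_\rr(\gamma)|}{\dim\rr}\le\frac{2\sqrt{p+1}}{p-1}\le p^{-1/3},
\]
and \eqref{hyp} holds again with $T=\frac13\log p$. Theorem \ref{local} applies to every sequence of such representations, which gives (3). \qed

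\medskip
We close with what is left open. All the resonances found here have small imaginary part. We do not prove that resonances of large covers accumulate at the other points of the line $\{\Re s=\delta/2\}$. Nor do we settle the conjecture of \cite{JN1}, which concerns high frequencies on a fixed surface. Our construction uses that $B(\delta/2)$ is both symmetric and self-adjoint, so that the same operator $M_0$ linearizes \eqref{BP} and governs the Hilbert--Schmidt norms \eqref{HSsum}. At $\delta/2+it$ with $t\neq0$, these two roles are played by different operators.

\end{document}
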